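\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\svert}{\,|\,}

\begin{document}

\title[Finitely presented non-Hopfian small cancellation groups]
{Finitely presented two generator non-Hopfian small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F06, 20F65}

\begin{abstract}
For every $\lambda>1/4$ we construct infinitely many non-Hopfian groups, each with a finite presentation on two generators that satisfies $C'(\lambda)$ and $T(4)$. In particular, there are finite two generator $C(4)$-$T(4)$ presentations of non-Hopfian groups. The bound $1/4$ is optimal. The construction starts from a nonpositively curved complex of $18$ squares whose fundamental group is non-Hopfian. We also give non-Hopfian groups with a finite $C(3)$-$T(6)$ presentation, and with infinite two generator $C'(\lambda)$-$T(4)$ presentations for every $\lambda>0$. This determines all pairs $(p,q)$ for which some finitely generated $C(p)$-$T(q)$ group is non-Hopfian.
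\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A group is {\it Hopfian} if each of its surjective endomorphisms is injective. Finitely generated residually finite groups are Hopfian by Mal'cev~\cite{Mal}. So are hyperbolic groups, by Sela~\cite{Sela} and Reinfeldt and Weidmann~\cite{RW}, and lacunary hyperbolic groups, by Coulon and Guirardel~\cite{CG}. The classical non-Hopfian groups are those of Neumann~\cite{Neum}, Higman~\cite{Higman}, and Baumslag and Solitar~\cite{BS}. Later, Wise~\cite{Wise1} found a non-Hopfian group that is automatic and CAT(0), and Kim and Lee~\cite{KL} found one that is hyperbolic relative to a Hopfian subgroup.

Among small cancellation groups, those with a finite $C(p)$-$T(q)$ presentation, $1/p+1/q<1/2$, are hyperbolic and therefore Hopfian. The borderline cases are $C(4)$-$T(4)$, $C(3)$-$T(6)$ and $C(6)$. Wise~\cite{Wise2} and Burger and Mozes~\cite{BM} showed that a finite $C(4)$-$T(4)$ presentation need not define a residually finite group. Lee and Sakuma~\cite{LS} used the relators of $2$-bridge link groups to construct two generator $C(4)$-$T(4)$ presentations of non-Hopfian groups. Their presentations have infinitely many relators, and their endomorphism carries each relator to the next one.

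Our main result shows that finitely many relators suffice, even under the strongest metric condition for which this is possible.

\begin{theorem}
\label{thm:main}
For every $\lambda>1/4$ there are infinitely many pairwise non-isomorphic torsion-free non-Hopfian groups, each of which has a finite presentation $\langle u,v\svert r_1=\cdots=r_n=1\rangle$ satisfying $C'(\lambda)$ and $T(4)$. In particular, there are such groups with finite two generator presentations satisfying $C(4)$ and $T(4)$.
\end{theorem}

The statement is false for $\lambda=1/4$, because finite $C'(1/4)$-$T(4)$ presentations define hyperbolic groups. Each group in Theorem~\ref{thm:main} is both a quotient of the following explicit group and a group that maps onto it. Throughout the paper, $\bar g$ stands for $g^{-1}$.

\begin{theorem}
\label{thm:square}
The group
\[
G=\langle a,b,x,y,s\svert
axay=a\bar xb\bar x=a\bar y\bar b\bar y=bxb\bar y=1,\
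sa\bar s=x^3,\ sb\bar s=y^3\rangle
\]
is generated by $x$ and $s$, and is the fundamental group of a nonpositively curved square complex with $18$ squares. The assignment
\[
\varphi:\quad a\mapsto b^3,\quad b\mapsto\bar a^3,\quad x\mapsto y^3,\quad y\mapsto\bar x^3,\quad s\mapsto s
\]
defines an epimorphism $G\to G$ that is not injective.
\end{theorem}

Thus a group acting freely and cocompactly on a CAT(0) cube complex can be non-Hopfian, and so, by~\cite{NR}, can a biautomatic group. We know of no earlier example of either kind. A similar construction handles a second borderline case.

\begin{theorem}
\label{thm:triangle}
There is a non-Hopfian group with a presentation on $49$ generators and $49$ relators of length $3$ that satisfies $C(3)$ and $T(6)$.
\end{theorem}

If infinitely many relators are allowed, as in~\cite{LS}, then the pieces can be made as short as we like, by an elementary argument.

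\begin{theorem}
\label{thm:infinite}
Let $m\ge 18$, let $w=\prod_{j=1}^{m}(uv)^{m+2j-1}(\bar u\bar v)^{m+2j}$, and let $f$ be the endomorphism of the free group $F(u,v)$ with $f(u)=uvu$ and $f(v)=vuv$. Put $r_n=f^n(uvf(w))$. Then the presentation $\langle u,v\svert r_0=r_1=r_2=\cdots=1\rangle$ satisfies $C'(3/m)$ and $T(4)$, and defines a non-Hopfian group.
\end{theorem}

\begin{corollary}
\label{cor:classification}
Let $p,q\ge 3$ be integers.
\begin{enumerate}
\item[\rm (1)] Some $C(p)$-$T(q)$ presentation with finitely many generators defines a non-Hopfian group if and only if either $q\le 4$, or $p=3$ and $q\le 6$.
\item[\rm (2)] Suppose $(p,q)\ne(6,3)$. Some finite $C(p)$-$T(q)$ presentation defines a non-Hopfian group if and only if $1/p+1/q\ge 1/2$.
\end{enumerate}
\end{corollary}

\begin{remark}
(1) We have not been able to decide whether a finite $C(6)$ presentation can define a non-Hopfian group. This is the one case missing from Corollary~\ref{cor:classification}(2).

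(2) Theorems~\ref{thm:square} and~\ref{thm:triangle} follow the scheme of~\cite{Higman} and, more closely,~\cite{Wise1}: an endomorphism that raises generators to powers becomes surjective after an HNN extension. Wise's base group is $\ZZ^2$, while ours are arithmetic lattices in positive characteristic. The first four relators of $G$ present the lattice of Stix and Vdovina~\cite{SV} over $\mathbb F_3(t)$ (see also~\cite{Caprace}). Power endomorphisms of their lattices were found by Bondarenko~\cite{Bond}. The base group for Theorem~\ref{thm:triangle} is the $\tilde A_2$-group of~\cite{EH,CMSZ}. No arithmetic is needed below, and all the identities we use are checked by hand.

(3) The proof of Theorem~\ref{thm:main} replaces the edges of a complex by long words, in the spirit of Rips~\cite{Rips}. As in~\cite{LS}, the words are alternating, and pieces are controlled by the lengths of positive and negative subwords.
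\end{remark}

Section~\ref{sec:preliminaries} collects definitions and two combinatorial lemmas. Theorem~\ref{thm:square} is proved in Section~\ref{sec:square}, and is used in Section~\ref{sec:main} to prove Theorem~\ref{thm:main}. Sections~\ref{sec:triangle} and~\ref{sec:infinite} contain the remaining proofs.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Small cancellation conditions}

Given a presentation with cyclically reduced relators, let $R$ consist of all cyclic permutations of the relators and of their inverses. A {\it piece} is a nonempty common initial subword of two distinct elements of $R$. We use the conditions of~\cite[Chapter~V]{LyS}.
\begin{itemize}
\item[$C(p)$:] No element of $R$ is a product of fewer than $p$ pieces.
\item[$C'(\lambda)$:] If a piece $w$ is an initial subword of $r\in R$, then $|w|<\lambda|r|$.
\item[$T(q)$:] If $3\le n<q$ and $r_1,\dots,r_n\in R$ satisfy $r_{i+1}\ne r_i^{-1}$ for all $i$ modulo $n$, then some product $r_ir_{i+1}$ involves no cancellation.
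\end{itemize}
Note that $C'(1/p)$ implies $C(p+1)$. Besides Britton's lemma for HNN extensions, we need the following known results.

\begin{proposition}
\label{prop:known}
\begin{enumerate}
\item[\rm (1)] {\rm (\cite{GS,Sela,RW})} A group with a finite $C(p)$-$T(q)$ presentation, where $1/p+1/q<1/2$, is hyperbolic, and hence Hopfian.
\item[\rm (2)] {\rm (see \cite{CCH,Gersten})} Suppose that a presentation satisfies $C(4)$ and $T(4)$, that no relator is a proper power, and that no relator is conjugate to another one or to its inverse. Then the presentation complex is aspherical.
\item[\rm (3)] {\rm (Greendlinger, see \cite[Chapter~V]{LyS})} Under $C'(1/6)$, every nonempty reduced word that represents $1$ contains more than half of an element of $R$.
\end{enumerate}
\end{proposition}

A word in $u,v$ is {\it alternating} if the letters $u^{\pm1}$ and $v^{\pm1}$ occur alternately in it, and {\it cyclically alternating} if in addition its length is even. It has {\it type} $(c,c')$ if it begins with $c^{\pm1}$ and ends with $c'^{\pm1}$. A {\it run} of a word, or of a cyclic word, is a maximal subword whose letters all have the same sign.

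\begin{lemma}
\label{lem:T4}
A presentation whose relators are cyclically alternating satisfies $T(4)$.
\end{lemma}

\begin{proof}
Each element of $R$ has type $(u,v)$ or $(v,u)$, and there is no cancellation in a product of two elements of the same type. Among three elements, two have the same type, and they are cyclically consecutive.
\end{proof}

\subsection{Coloured complexes}

Each edge of a combinatorial $2$-complex has two {\it half-edges}, one at each end. A {\it turn} is an unordered pair of distinct half-edges at a vertex. A reduced edge path passes through a turn between any two consecutive edges. The {\it corners} of a $2$-cell are the turns through which its boundary passes. Thus the half-edges and the corners at a vertex are the vertices and the edges of its link.

\begin{definition}
An {\it admissible complex} is a finite connected combinatorial $2$-complex in which each half-edge is given one of two {\it colours}, $u$ or $v$, such that:
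\begin{enumerate}
\item[(A1)] each $2$-cell is attached along a cyclically reduced path of length $4$ or $5$;
\item[(A2)] the two half-edges of each corner have different colours;
\item[(A3)] no turn occurs more than once as a corner.
\end{enumerate}
A turn is {\it straight} if its half-edges have the same colour. It is {\it free} if it is neither straight nor a corner. A reduced edge path is {\it straight} if it passes only through straight turns (at its interior vertices).
\end{definition}

The links of an admissible complex are simple bipartite graphs. So an admissible complex made of squares is nonpositively curved, by the link condition~\cite[Chapter~II.5]{BH}.

For an edge $e$, let $\varepsilon(e)\in\ZZ/2$ be $1$ if its half-edges have the same colour, and $0$ otherwise. Extend $\varepsilon$ additively to paths. The colour changes an even number of times around a closed path. Hence, for a cyclically reduced closed path $\gamma$,
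\begin{equation}
\label{eq:parity}
\varepsilon(\gamma)\equiv\#\{\text{straight turns of $\gamma$, read cyclically}\}\pmod 2.
\end{equation}
The same formula holds for any closed path if a backtrack is counted as a straight turn. By (A2), $\varepsilon$ vanishes on the boundaries of $2$-cells, so it induces a homomorphism from the fundamental group to $\ZZ/2$.

\begin{lemma}
\label{lem:attach}
Let $Z$ be an admissible complex with a vertex $o$, and let $\gamma_1,\dots,\gamma_4$ be straight paths from $o$ to $o$, all of length $\ell\ge2$. Suppose that $\gamma_1\gamma_2\gamma_3\gamma_4$ passes through three distinct free turns at the three junctions. Then $Z$ is contained in an admissible complex $Z'$ with the following properties.
\begin{enumerate}
\item[\rm (1)] $Z'$ deformation retracts onto $Z$ and has $\ell^2$ new $2$-cells. The only turns of $Z$ that become corners are the three given ones.
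\item[\rm (2)] $Z'$ has a new loop $e$ at $o$, homotopic to $\gamma_1\gamma_2\gamma_3\gamma_4$. It occurs in only one $2$-cell, a pentagon, where it lies between the last half-edge of $\gamma_4$ and the first half-edge of $\gamma_1$.
\item[\rm (3)] The initial half-edge of $e$ and the first half-edge of $\gamma_1$ have different colours. So do the terminal half-edge of $e$ and the last half-edge of $\gamma_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an $\ell\times\ell$ grid of squares, and insert an extra boundary edge at one of its four corners, so that the square there becomes a pentagon. Add a loop $e$ to $Z$, and attach this disc along $\gamma_1\gamma_2\gamma_3\gamma_4\bar e$. The interior vertices and edges of the grid are new cells. Since $e$ occurs once in the attaching path, $Z'$ deformation retracts onto $Z$.

Colour the half-edges of $e$ as in (3). At an interior vertex of the grid, colour the horizontal half-edges $u$ and the vertical ones $v$. Every other new half-edge lies at an interior vertex of some $\gamma_i$, where $\gamma_i$ passes through a straight turn; give it the colour that this turn does not have. Then (A2) holds. Apart from the three given turns, each new corner involves a new half-edge. Each new half-edge lies in at most two corners, and the other half-edges of these corners are distinct because the $\gamma_i$ are reduced. So (A3) holds.
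\end{proof}

A {\it labelling} of a graph assigns a group element to each oriented edge, with inverse elements for opposite orientations. The label of a path is the product of the labels of its edges.

\begin{lemma}
\label{lem:paths}
Let $\Theta$ be a finite connected labelled graph that is not a cycle and has all valences at least $2$. Suppose that the lengths of its cyclically reduced closed paths have greatest common divisor $1$, and that some nonempty such path has label $1$. Let $\gamma$ be a path from $\nu$ to $\nu'$, and let $\eta,\eta'$ be half-edges at $\nu,\nu'$. Then, for all sufficiently large $\ell$ of one parity, there is a reduced path of length $\ell$ that begins with $\eta$, ends with $\eta'$, and has the same label as $\gamma$.
\end{lemma}

\begin{proof}
Consider the directed graph whose vertices are the oriented edges of $\Theta$, with an arrow from $e$ to $e'$ when $ee'$ is a reduced path. It is strongly connected (see~\cite{KS}), and its period is $1$ by hypothesis. So there are reduced paths in $\Theta$ of every large length with prescribed first and last half-edges.

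Let $\kappa$ be a nonempty cyclically reduced closed path with label $1$. We may base it at a vertex of valence at least $3$, and choose a half-edge $\eta_0$ there that is neither the first nor the last half-edge of $\kappa$. For any half-edge $\xi$ and any large $n$, take a reduced path $\delta$ of length $n$ that begins with $\xi$ and ends with $\eta_0$. Then $K_\xi=\delta\kappa\bar\delta$ is a reduced path of length $2n+|\kappa|$ with label $1$, and it begins and ends with $\xi$.

We may assume that $\gamma$ is reduced and nonempty, replacing it by $K_\eta$ if it reduces to a point. If $\gamma$ does not begin with $\eta$, put $K_\eta$ in front of it. Otherwise put $K_\eta K_\xi$ in front of it, where $\xi\ne\eta$ is a half-edge at $\nu$. Treat the other end in the same way. Varying $n$ in one of the factors gives the required lengths.
\end{proof}

\section{Proof of Theorem~\ref{thm:square}}
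\label{sec:square}

Let
\[
\Gamma=\langle a,b,x,y\svert axay=a\bar xb\bar x=a\bar y\bar b\bar y=bxb\bar y=1\rangle .
\]
The sixteen corners of the four relators give the following table, in which the entry in row $h$ and column $k$ equals $hk$ in $\Gamma$.
\[
\begin{array}{c|cccc}
 & x & \bar x & y & \bar y\\ \hline
a & \bar y\bar a & x\bar b & \bar x\bar a & yb\\
\bar a & \bar x b & ya & \bar y\bar b & xa\\
b & y\bar b & x\bar a & \bar y a & \bar x\bar b\\
\bar b & \bar x a & \bar y b & xb & y\bar a
\end{array}
\]
Each pair $(h,k)$ comes from exactly one corner. So the link of the presentation complex of $\Gamma$ is the complete bipartite graph $K_{4,4}$, and the universal cover is a product of two trees. In particular, $\langle a,b\rangle$ and $\langle x,y\rangle$ are free groups of rank $2$ that intersect trivially. Hence $G$ is the HNN extension of $\Gamma$ in which $s$ conjugates $\langle a,b\rangle$ to $\langle x^3,y^3\rangle$. Since
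\[
a=\bar sx^3s,\qquad b=x\bar ax,\qquad y=\bar a\bar x\bar a,
\]
the group $G$ is generated by $x$ and $s$.

Each of the next twelve identities follows by applying the table three times.
\begin{align}
a\cdot\bar x^3&=x\bar yx\cdot\bar a,&
a\cdot x\bar yx&=\bar yx\bar y\cdot\bar a,&
a\cdot\bar yx\bar y&=y^3\cdot\bar a;\label{eq:c1}\\
a\cdot x^3&=\bar y\bar xy\cdot\bar b,&
a\cdot\bar y\bar xy&=yx\bar y\cdot\bar b,&
a\cdot yx\bar y&=\bar x^3\cdot\bar b;\label{eq:c2}\\
a\cdot y^3&=\bar x\bar yx\cdot b,&
a\cdot\bar x\bar yx&=xy\bar x\cdot b,&
a\cdot xy\bar x&=\bar y^3\cdot b;\label{eq:c3}\\
b\cdot\bar x^3&=xyx\cdot\bar b,&
b\cdot xyx&=yxy\cdot\bar b,&
b\cdot yxy&=\bar y^3\cdot\bar b.\label{eq:c4}
\end{align}

\begin{lemma}
\label{lem:endo}
The assignment $\varphi$ defines an endomorphism of $G$.
\end{lemma}

\begin{proof}
The lines \eqref{eq:c1}--\eqref{eq:c4} give, respectively,
\[
a^3\bar x^3a^3\bar y^3=1,\quad a^3x^3b^3x^3=1,\quad
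a^3y^3\bar b^3y^3=1,\quad b^3\bar x^3b^3y^3=1.
\]
Up to inversion and cyclic permutation, these words are the images under $\varphi$ of the fourth, third, second and first relators of $\Gamma$. The last two relations of $G$ are sent to $sb^3\bar s=y^9$ and $s\bar a^3\bar s=\bar x^9$, which hold in $G$.
\end{proof}

\begin{lemma}
\label{lem:nonhopf}
The endomorphism $\varphi$ is surjective and is not injective.
\end{lemma}

\begin{proof}
Put $\alpha=\bar s\bar ys$ and $\beta=\bar sxs$. Then $\varphi(\alpha)=\bar sx^3s=a$ and $\varphi(\beta)=\bar sy^3s=b$. Let
\[
g=\alpha\bar y\beta\,\alpha^2y\alpha^2
=\bar s\bar ys\cdot\bar y\cdot\bar sx\bar y^2s\cdot y\cdot\bar s\bar y^2s .
\]
By \eqref{eq:c1} and \eqref{eq:c2},
\[
\varphi(g)=(ax^3b)(a^2\bar x^3a^2)=(\bar y\bar xy)(\bar yx\bar y)=\bar y^2 .
\]
So the image of $\varphi$ contains $s$, $a$, $b$ and $\varphi(gx)=y$. It therefore contains $x=\bar a\bar y\bar a$ as well.

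The commutator $gx\bar g\bar x$ is sent to $\bar y^2y^3y^2\bar y^3=1$. None of $\bar y$, $x\bar y^2$, $\bar y^2$ lies in $\langle x^3,y^3\rangle$, and neither $x$ nor $y$ lies in $\langle a,b\rangle$. Hence $gx\bar g\bar x\ne1$ by Britton's lemma.
\end{proof}

We now cut the presentation complex of $G$, whose vertex we call $o$, into squares. Divide each of the loops $a$ and $b$ into three edges, called {\it horizontal}. Each $2$-cell of $\Gamma$ has two opposite sides labelled $a^{\pm1}$ or $b^{\pm1}$. Cut it into three squares by two {\it cross edges}, which join corresponding division points of these sides. Cut the $2$-cell $sa\bar s\bar x^3$ into three squares by two {\it rungs} parallel to $s$; they run from $o$ to the two division points of $a$. Do the same for $sb\bar s\bar y^3$. The result is a complex $X$ with $18$ squares and $\pi_1(X,o)=G$.

Give the colour $u$ to the half-edges of the horizontal edges, and to the initial half-edges of $s$ and of the rungs. Give the colour $v$ to all other half-edges.

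\begin{lemma}
\label{lem:X}
The complex $X$ is admissible. The following thirteen turns at $o$ are free:
\begin{enumerate}
\item[\rm (1)] the initial half-edge of a rung ending on $a$, with a half-edge of $y$;
\item[\rm (2)] the initial half-edge of a rung ending on $b$, with a half-edge of $x$;
\item[\rm (3)] the initial half-edge of $s$ or of a rung, with the terminal half-edge of $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a division point the link is $K_{2,5}$, with the two horizontal half-edges on one side. The link at $o$ consists of the graph $K_{4,4}$ coming from $\Gamma$ and the following edges. The initial half-edge of $s$ is joined once to each half-edge of $x$ and $y$. The terminal half-edge of $s$ is joined once to each of the four horizontal half-edges at $o$. The initial half-edge of a rung ending on $a$ (resp.\ $b$) is joined once to each half-edge of $x$ (resp.\ $y$). Both assertions follow.
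\end{proof}

In particular $X$ is nonpositively curved, and Theorem~\ref{thm:square} is proved. \qed

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

We may assume that $1/4<\lambda\le1/3$. The plan is to construct a presentation $H=\langle u,v\svert r_1,\dots,r_n\rangle$ and epimorphisms $G\to H\to G$ whose composite is $\varphi$. We first enlarge $X$, without changing its fundamental group, to a complex with two distinguished loops. These loops will become $u$ and $v$, and all other edges will become long alternating words.

\subsection{Enlarging the complex}

Let $Y$ be obtained from $X$ by halving every edge and cutting every square into four. Keep the colours at the old vertices. At the midpoint of an old edge, give the colour $u$ to the two half-edges along that edge and the colour $v$ to the others. At the centre of an old square, let the colours alternate. Then $Y$ is admissible, and the turns listed in Lemma~\ref{lem:X} are still free.

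Let $\chi:G\to\ZZ/2$ be the homomorphism induced by $\varepsilon$ on $Y$. By \eqref{eq:parity}, we have $\chi(x)=0$ and $\chi(s)=1$. Hence $\chi(\Gamma)=0$ and $\chi\circ\varphi=\chi$.

\begin{lemma}
\label{lem:Z}
There are admissible complexes $Z\supset Y$, with arbitrarily many $2$-cells, that have the following properties.
\begin{enumerate}
\item[\rm (1)] $Z$ deformation retracts onto $Y$, so that $\pi_1(Z,o)=G$.
\item[\rm (2)] $Z$ has loops $e_u$ and $e_v$ at $o$ with $\varphi([e_u])=x\bar s$ and $\varphi([e_v])=s$. Both half-edges of $e_u$ have colour $u$, and both half-edges of $e_v$ have colour $v$.
\item[\rm (3)] Each of $e_u,e_v$ occurs just once in the boundaries of the $2$-cells, and they lie in two different pentagons. In each case the two neighbouring half-edges in the pentagon are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Label the edges of $X$ by elements of $G$ as follows. The three edges of $a$ are labelled $b$, and the three edges of $b$ are labelled $\bar a$. The edges $x$ and $y$ are labelled $y^3$ and $\bar x^3$. The edge $s$ and the rungs are labelled $s$. The three identities in each of the lines \eqref{eq:c1}--\eqref{eq:c4} correspond to the three squares of a $2$-cell of $\Gamma$, and we label the cross edges accordingly. Up to inversion, their labels are
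\begin{equation}
\label{eq:cross}
x\bar yx,\ \ \bar yx\bar y,\ \ \bar y\bar xy,\ \ yx\bar y,\ \
\bar x\bar yx,\ \ xy\bar x,\ \ xyx,\ \ yxy .
\end{equation}
The boundary of every square now has label $1$, and a closed path $\gamma$ at $o$ has label $\varphi([\gamma])$.

Let $\Theta$ be the graph formed by $x$, $y$, $s$, the rungs and the cross edges, with the vertex $o$ split into two vertices $o_u$ and $o_v$ according to the colours of the half-edges. It has $6$ vertices, all of valence $5$, and $15$ edges. Reduced paths in $\Theta$ are straight in $X$, and they remain straight in $Y$. Each free turn in Lemma~\ref{lem:X} consists of a half-edge at $o_u$ and a half-edge at $o_v$. Choose nine of these turns, three for each of the three steps below.

\medskip
\noindent{\bf Claim.} {\it The labels of the closed paths of $\Theta$ at $o_v$ form the group $\langle x,y\rangle$, and $\Theta$ satisfies the hypotheses of Lemma~\ref{lem:paths}.}

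\begin{proof}[Proof of Claim]
The edge $s$ and the rungs form a spanning tree of $\Theta$. They all start at $o_u$ and have label $s$. So the group in question is generated by $y^3$, $x^3$ and the words \eqref{eq:cross}. It contains $(\bar y\bar xy)(\bar yx\bar y)=\bar y^2$, hence $y$, and hence $x$. The fundamental group of $\Theta$ is free of rank $10$, so it does not map injectively onto $\langle x,y\rangle$. Finally, $x$ is a closed path of length $1$.
\end{proof}

\noindent{\bf Step 1.} There is a homomorphism $G\to\ZZ/2$ that sends each of the five generators to $1$, and it sends the label of every edge of $\Theta$ to $1$. So a path in $\Theta$ with trivial label has even length. By Lemma~\ref{lem:paths}, for every large even $\ell$ there are reduced paths $\gamma_1,\dots,\gamma_4$ in $\Theta$, of length $\ell$ and with trivial label, such that $\gamma_1,\gamma_3$ are closed at $o_v$, the paths $\gamma_2,\gamma_4$ are closed at $o_u$, and the three junctions are the first three chosen turns. Apply Lemma~\ref{lem:attach} to these paths in $Y$, where they have length $2\ell$. We obtain a complex $Y_1$ with a new loop $t$ such that $\varphi([t])=1$. The initial and terminal half-edges of $t$ have colours $u$ and $v$.

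\medskip
Let $\Theta'$ be obtained from $\Theta$ by halving every edge and then adding $t$ as an edge from $o_u$ to $o_v$. In each halved edge, give the old label to the first half and the label $1$ to the second. Give $t$ the label $1$. The closed paths $x$ and $s\bar t$ have lengths $2$ and $3$ in $\Theta'$, so Lemma~\ref{lem:paths} applies to $\Theta'$.

Let $\gamma$ be a reduced path in $\Theta'$ of length $\ell\geq 1$ with both ends in $\{o_u,o_v\}$. It is straight in $Y_1$, and its label is $g=\varphi([\gamma])$. Since $\chi(g)=\chi([\gamma])$, formula \eqref{eq:parity} gives
\begin{equation}
\label{eq:length}
\chi(g)\equiv
\begin{cases}
\ell&\text{if $\gamma$ is closed in $\Theta'$,}\\
\ell-1&\text{otherwise}
\end{cases}
\pmod 2 .
\end{equation}

\medskip
\noindent{\bf Step 2.} By the Claim, there is a path from $o_v$ to $o_u$ with label $x\bar s$. We look for reduced paths in $\Theta'$ of the following kinds:
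\begin{itemize}
\item $\gamma_1$ goes from $o_v$ to $o_u$ and has label $x\bar s$;
\item $\gamma_2,\gamma_4$ are closed at $o_v$, and $\gamma_3$ is closed at $o_u$, all with label $1$.
\end{itemize}
We require the junctions to be the next three chosen turns, and the first half-edge of $\gamma_1$ to differ from the last half-edge of $\gamma_4$. By \eqref{eq:length}, any such paths have even length. So Lemma~\ref{lem:paths} provides them, all of the same length, which can be any large even number. Lemma~\ref{lem:attach} then produces the loop $e_u$.

\medskip
\noindent{\bf Step 3.} Repeat Step~2 with $o_u$ and $o_v$ interchanged, with the label $s$ for $\gamma_1$, and with the last three chosen turns. Again all lengths are even by \eqref{eq:length}. Lemma~\ref{lem:attach} produces the loop $e_v$. The resulting complex $Z$ has the required properties.
\end{proof}

Fix such a complex $Z$. By Lemma~\ref{lem:Z}(1), $\varepsilon$ induces $\chi$ on $\pi_1(Z,o)$. For each vertex $\nu$, choose a path $\tau_\nu$ from $o$ to $\nu$ with $\varepsilon(\tau_\nu)=0$, taking $\tau_o$ to be constant. This is possible because $\chi(s)=1$. For an edge $e$ from $\nu$ to $\nu'$, put
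\[
\rho(e)=\varphi([\tau_\nu\,e\,\bar\tau_{\nu'}])\in G .
\]
Under this labelling, the boundary of every $2$-cell has label $1$, and
\begin{equation}
\label{eq:rho}
\chi(\rho(e))=\varepsilon(e),\qquad
\rho(\gamma)=\varphi([\gamma])\ \text{ for closed paths $\gamma$ at $o$.}
\end{equation}

\subsection{Replacing edges by words}

Define $\pi:F(u,v)\to G$ by $\pi(u)=x\bar s$ and $\pi(v)=s$. This map is onto, since $x$ and $s$ generate $G$. Note that $\chi(\pi(u))=\chi(\pi(v))=1$.

\begin{lemma}
\label{lem:monoid}
Every element of $\ker\chi$ is the image under $\pi$ of an alternating word that is empty or has type $(u,v)$.
\end{lemma}

\begin{proof}
The images of these words form the submonoid $M$ of $G$ generated by
\[
\pi(uv)=x,\quad \pi(\bar u\bar v)=s\bar x\bar s,\quad
\pi(u\bar v)=x\bar s^2,\quad \pi(\bar uv)=s\bar xs .
\]
The monoid $\bar sMs$ contains $\bar x$ and $\bar sxs$. By the relations of $G$, it then contains, in turn,
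\begin{gather*}
a=(\bar sxs)^3,\qquad \bar b=\bar xa\bar x,\qquad \bar y=\bar b\bar x\bar b,\qquad b=\bar ya\bar y,\\
x=a\bar xb,\qquad \bar a=\bar xb\bar x,\qquad \bar s\bar xs=\bar a(\bar sxs)^2 .
\end{gather*}
So $M$ contains $x^{\pm1}$ and $sx^{\pm1}\bar s$. It also contains $\bar s^2=\bar x\cdot x\bar s^2$ and $s^2=sx\bar s\cdot s\bar xs$. Since $x$, $sx\bar s$ and $s^2$ generate the group $\ker\chi$, the lemma follows.
\end{proof}

By Lemma~\ref{lem:monoid}, there are alternating words $z$ and $z'$ of type $(u,v)$, each containing letters of both signs, such that
\begin{itemize}
\item $z$ begins and ends with $\bar u\bar v$, and $\pi(z)=\pi(uv)^{-1}$;
\item $z'$ begins and ends with $uv$, and $\pi(z')=\pi(\bar u\bar v)^{-1}$.
\end{itemize}
For $k\ge2$, put
\[
P_k=z(uv)^kz^{k-1},\qquad P'_k=z'(\bar u\bar v)^k(z')^{k-1},\qquad Q=uvz .
\]
These words are alternating, have type $(u,v)$, and lie in $\ker\pi$. The displayed subwords $(uv)^k$ and $(\bar u\bar v)^k$ are runs. We call them {\it markers}.

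Put $W_{e_u}=u$ and $W_{e_v}=v$. Orient every other edge $e$ of $Z$, and let $\eta$ and $\eta'$ be its initial and terminal half-edges. Let $A_e$ be the empty word if $\eta$ has colour $u$, and the letter $v$ otherwise. Let $B_e$ be the empty word if $\eta'$ has colour $v$, and the letter $u$ otherwise. Then $|A_e|+|B_e|\equiv\varepsilon(e)\pmod2$. So, by \eqref{eq:rho} and Lemma~\ref{lem:monoid}, there is an alternating word $M_e$, empty or of type $(u,v)$, with $\pi(A_eM_eB_e)=\rho(e)$. Define
\[
W_e=A_e\,P_{k(\eta)}\,M_e\,Q^N\,P'_{k(\eta')}\,B_e ,
\]
where the integers $k(\cdot)\ge2$ and $N\ge1$ are chosen below. Put $W_{\bar e}=W_e^{-1}$, and extend $W$ multiplicatively to edge paths.

For every oriented edge $e$, the word $W_e$ is alternating, its type is the pair of colours of the half-edges of $e$, and
\begin{equation}
\label{eq:piW}
\pi(W_e)=\rho(e).
\end{equation}
For each $2$-cell $D$ of $Z$, put $r_D=W_{\partial D}$, and let
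\[
H=\langle u,v\svert r_D=1\ \text{ for all $2$-cells $D$ of $Z$}\rangle .
\]
By (A2), each $r_D$ is cyclically alternating.

Consider a run of a cyclic word $r_D^{\pm1}$ that is not a marker or the inverse of one. It contains no complete copy of $z^{\pm1}$ or $(z')^{\pm1}$. Two consecutive displayed copies of these words are separated either by a marker (or its inverse), or by a word whose length is bounded independently of $k(\cdot)$ and $N$. So the length of such a run is at most a constant $C_0$ that does not depend on $k(\cdot)$ or $N$. Now choose the integers $k(\eta)$ to be pairwise distinct and greater than $C_0$. Call a run {\it long} if its length exceeds $C_0$.

\begin{lemma}
\label{lem:cancellation}
If $N$ is large enough, then the presentation of $H$ satisfies $C'(\lambda)$ and $T(4)$, and its presentation complex is aspherical.
\end{lemma}

\begin{proof}
Condition $T(4)$ follows from Lemma~\ref{lem:T4}.

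Read the boundary of a $2$-cell in either direction, omitting $e_u$ and $e_v$. Call each pair of consecutive half-edges $(\eta,\eta')$, belonging to consecutive edges, a {\it joint}. All joints are corners, with two exceptions, one at $e_u$ and one at $e_v$. By Lemma~\ref{lem:Z}, these two are straight turns of different colours. Hence, by (A2) and (A3), an ordered pair $(\eta,\eta')$ that is a joint determines the $2$-cell, the position on its boundary, and the direction of reading.

Let $e$ be an oriented edge other than $e_u^{\pm1},e_v^{\pm1}$, taken with either orientation. Then $W_e$ contains exactly two long runs. The first is positive, and its length is twice the number $k(\cdot)$ of the initial half-edge of $e$. The second is negative, and its length is twice that of the terminal half-edge. So, in a cyclic word $r_D^{\pm1}$, a negative long run of length $2k(\eta)$ is followed by a positive long run of length $2k(\eta')$ exactly at a joint $(\eta,\eta')$. Define the {\it signature} of this joint to be the subword that starts at the letter before the first of these runs and ends at the letter after the second.

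A signature determines the lengths of its two long runs, and so it determines its joint. Therefore each signature occurs exactly once among all the cyclic words $r_D^{\pm1}$. It follows that no piece contains a signature. It also follows that no $r_D$ is a proper power, or is conjugate to $r_{D'}^{\pm1}$ with $D'\ne D$.

The lengths of the signatures do not depend on $N$. Between two consecutive signatures there are at most $N|Q|+C_1$ letters, where $C_1$ does not depend on $N$. So every piece has length at most $N|Q|+C_2$, where $C_2$ does not depend on $N$. On the other hand, each $2$-cell has at least four sides other than $e_u$ and $e_v$, so $|r_D|\ge4N|Q|$. As $\lambda>1/4$, condition $C'(\lambda)$ holds for large $N$. As $\lambda\le1/3$, so does $C(4)$, and Proposition~\ref{prop:known}(2) gives asphericity.
\end{proof}

\begin{lemma}
\label{lem:H}
The group $H$ is non-Hopfian.
\end{lemma}

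\begin{proof}
The assignment $\gamma\mapsto W_\gamma$ induces a homomorphism $\iota:G=\pi_1(Z,o)\to H$. It is onto, because $\iota([e_u])=u$ and $\iota([e_v])=v$. By \eqref{eq:piW}, we have $\pi(r_D)=\rho(\partial D)=1$, so $\pi$ induces an epimorphism $\hat\pi:H\to G$. By \eqref{eq:rho} and \eqref{eq:piW}, we have $\hat\pi\circ\iota=\varphi$.

Thus $\iota\circ\hat\pi:H\to H$ is onto. If it were injective, then $\hat\pi$ would be bijective and $\iota$ would be injective. Then $\varphi$ would be injective, contrary to Lemma~\ref{lem:nonhopf}.
\end{proof}

By Lemma~\ref{lem:cancellation}, the group $H$ is torsion-free, and its Euler characteristic is $n-1$, where $n$ is the number of $2$-cells of $Z$. Since $n$ can be arbitrarily large, we obtain infinitely many isomorphism classes. This proves Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:triangle}}
\label{sec:triangle}

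In this section the index $i$ is taken modulo $7$. Let
\[
\Lambda=\langle c_0,\dots,c_6\svert c_ic_{i+1}c_{i+3}=1\ \text{ for all }i\rangle ,
\]
so that the relators correspond to the triples $013$, $124$, $235$, $346$, $450$, $561$, $602$. The shift $c_i\mapsto c_{i+1}$ is an automorphism. In the link $L$ of the presentation complex, the terminal half-edge of $c_i$ is joined to the initial half-edge of $c_j$ exactly when $j-i\in\{1,2,4\}$. So $L$ is the incidence graph of the Fano plane. It is bipartite and has girth $6$.

Put $g_i=c_i\bar c_{i+2}$.

\begin{lemma}
\label{lem:Lambda}
We have $g_i^2=c_ic_{i+3}c_{i+1}$. There is an endomorphism $\psi$ of $\Lambda$ with $\psi(c_i)=c_{-i}^{-2}$, and it satisfies $\psi(g_i)=\bar c_{5-i}\,g_{2-i}^{-2}\,c_{5-i}$.
\end{lemma}

\begin{proof}
Since $g_0=(\bar c_5\bar c_4)\bar c_2=\bar c_5c_1$, we have $g_0^2=c_0(\bar c_2\bar c_5)c_1=c_0c_3c_1$. The first assertion follows by shifting.

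The element $c_0^2c_1^2c_5^2$ is conjugate to
\[
(c_5c_0)(c_0c_1)(c_1c_5)=\bar c_4\bar c_3\bar c_6=1 .
\]
The image of $c_ic_{i+1}c_{i+3}$ under $\psi$ is the inverse of $c_{-i-3}^2c_{-i-1}^2c_{-i}^2$, which is a cyclic permutation of a shift of $c_0^2c_1^2c_5^2$. So $\psi$ is well defined.

Finally,
\[
\bar c_5c_0^2\bar c_5=\bar c_5(\bar c_3\bar c_1)(\bar c_6\bar c_2)\bar c_5=c_2c_5c_3=g_2^2 .
\]
Hence $\bar c_0^2c_5^2=\bar c_5g_2^{-2}c_5$. Shifting by $-i$ gives the formula for $\psi(g_i)=\bar c_{-i}^2c_{5-i}^2$.
\end{proof}

The differences of consecutive indices in the cyclic words $c_ic_{i+3}c_{i+1}$ and $c_i^3$ lie in $\{0,3,5,6\}$. So each turn of these words consists of two nonadjacent vertices of $L$ in different classes of the bipartition. Such vertices are at distance at least $3$. If the $2$-cells are made into equilateral triangles, then the complex is nonpositively curved and these words are closed local geodesics. In particular, $g_i$ and $c_i$ have infinite order, and we can form the multiple HNN extension
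\[
G'=\langle\Lambda,t_0,\dots,t_6\svert \bar t_i\,g_i^2\,t_i=c_{i-1}^3\ \text{ for all }i\rangle .
\]

\begin{lemma}
The group $G'$ is non-Hopfian.
\end{lemma}

\begin{proof}
Extend $\psi$ by $\psi(t_i)=\bar c_{5-i}t_{2-i}$. By Lemma~\ref{lem:Lambda},
\[
\psi(\bar t_ig_it_i)=\bar t_{2-i}\,g_{2-i}^{-2}\,t_{2-i}=c_{1-i}^{-3},
\qquad \psi(c_{i-1})=c_{1-i}^{-2}.
\]
The square of the first element is the cube of the second, so $\psi$ is an endomorphism of $G'$. The same two formulas show that its image contains every $c_i$. It therefore contains every $t_i$. They also show that $\psi$ kills the commutator of $\bar t_0g_0t_0$ and $c_6$. This commutator is nontrivial by Britton's lemma, since $g_0\notin\langle g_0^2\rangle$ and $c_6\notin\langle c_6^3\rangle$.
\end{proof}

It remains to triangulate the new relators. Fix $i$, and write $(p_0,p_1,p_2)=(c_i,c_{i+3},c_{i+1})$ and $c=c_{i-1}$. Replace $t_i$ by six generators $t_{i,k},d_{i,k}$ with $k\in\ZZ/3$, where $t_{i,0}=t_i$. Replace the relation of $t_i$ by the six relations
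\[
p_k\,t_{i,k+1}=d_{i,k},\qquad t_{i,k}\,c=d_{i,k}\qquad(k\in\ZZ/3).
\]
Doing this for all $i$ gives a presentation of $G'$ with $49$ generators and $49$ relators of length $3$.

Write $e^+$ and $e^-$ for the initial and terminal half-edges of a generator $e$. The new link is obtained from $L$ by adding, for each $i$ and $k$, the two arcs
\[
(p_k^-,\ t_{i,k+1}^+,\ d_{i,k+1}^+,\ p_{k+1}^+)
\quad\text{and}\quad
(c^-,\ d_{i,k}^-,\ t_{i,k+1}^-,\ c^+).
\]
These arcs have length $3$ and disjoint interiors, and each joins two vertices at distance at least $3$ in $L$. So the new link has girth $6$. Since it has no double edges, all pieces have length $1$, and $C(3)$ holds. A sequence of $n$ relators violating $T(6)$ would give a cyclically reduced closed path of length $n\le5$ in the link. So $T(6)$ holds, and Theorem~\ref{thm:triangle} is proved. \qed

\section{Proof of Theorem~\ref{thm:infinite} and Corollary~\ref{cor:classification}}
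\label{sec:infinite}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
We have $f(uv)=(uv)^3$ and $f(\bar u\bar v)=(\bar u\bar v)^3$. So $r_n$ is cyclically alternating, and $T(4)$ holds by Lemma~\ref{lem:T4}. The cyclic word $r_n$ has $2m$ runs. Their lengths are $2\cdot3^ne_i$, where $e_1=3m+4$ and $e_i=3(m+i)$ for $2\le i\le2m$. The $e_i$ are distinct and satisfy $3m<e_i\le9m$. So the numbers $2\cdot3^ne_i$ are pairwise distinct as $n$ and $i$ vary.

A subword that meets three consecutive runs determines the length and the sign of the middle one. It therefore occurs only once among the cyclic words $r_n^{\pm1}$. Hence a piece in $r_n^{\pm1}$ meets at most two runs, and its length is at most $36m\cdot3^n$. Since $|r_n|>12m^2\cdot3^n$, condition $C'(3/m)$ holds. As $m\ge18$, so does $C'(1/6)$.

Since $f(r_n)=r_{n+1}$, the map $f$ induces an endomorphism of the group. Its image contains $f(w)=(uv)^{-1}$, $f(u)=(uv)u$ and $f(v)=v(uv)$, so it is onto. It kills the reduced word $uvw^3$, because $f(uvw^3)=(uv)^3f(w)^3$. Suppose that $uvw^3$ represents $1$. By Proposition~\ref{prop:known}(3), it contains more than half of a cyclic permutation of some $r_n^{\pm1}$. Such a subword has length greater than $6m^2\cdot3^n>36m\cdot3^n$, so it contains a complete run of $r_n^{\pm1}$, whose length exceeds $6m$. But every run of $uvw^3$ has length at most $6m$. So the endomorphism is not injective.
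\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
(2) If $1/p+1/q<1/2$, there is no example, by Proposition~\ref{prop:known}(1). Otherwise, since $(p,q)\ne(6,3)$, condition $C(p)$-$T(q)$ follows from one of $C(4)$-$T(4)$, $C(3)$-$T(6)$ and $C(5)$. Theorems~\ref{thm:main} and~\ref{thm:triangle} cover the first two. For the third, take the non-Hopfian group $\langle a,t\svert ta^2\bar t\bar a^3\rangle$ of~\cite{BS}. Its pieces are $t^{\pm1}$, $a^{\pm1}$ and $a^{\pm2}$, so it satisfies $C(5)$.

(1) Examples exist for $q\le4$ by Theorem~\ref{thm:infinite}, and for $p=3$, $q\le6$ by Theorem~\ref{thm:triangle}. In all other cases, $q\ge5$ and $1/p+1/q<1/2$. We use the standard fact that under $T(5)$ all pieces have length $1$. Indeed, suppose that $cdw_1$ and $cdw_2$ are distinct elements of $R$, where $c$ and $d$ are letters. Then $r=dw_1c$ and $r'=(dw_2c)^{-1}$ give a sequence $r,r',r,r'$ that violates $T(5)$. So an element of $R$ is determined by its first two letters, and the presentation is finite. The group is Hopfian by Proposition~\ref{prop:known}(1).
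\end{proof}

\end{document}
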